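\documentclass[11pt, reqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=0.95in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}

\title{The scaling relation between walks, half-plane walks and bridges\\ on the square lattice}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Hammersley--Welsh argument bounds the generating function $\chi$ of self-avoiding walks in terms of the generating functions $H$ of half-plane walks and $B$ of bridges. Scaling theory predicts a much more precise connection: by laws of Barber (1973) and of Duplantier and Guttmann (2019), the corresponding critical exponents should satisfy $\gamma+\gamma_b=2\gamma_1$. We prove this relation on $\Z^2$, without assuming that any exponent exists, in the form
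\[
cH(z)^2\leq \chi(z)B(z)\leq C\log^3(1/\eps)\,H(z)^2,\qquad z=(1-\eps)z_c.
\]
A version holds at every fixed length. It follows that the probability that two half-plane walks avoid each other is $1/B(z)$ up to a polylogarithmic factor. The proof shows that certain pairs of reflections of a planar walk commute, and uses this to remove almost all of the multiplicity from unfolding.
\end{abstract}

\section{Introduction}

Let $c_n$ be the number of $n$-step \textbf{self-avoiding walks} (SAWs) on $\Z^2$ that start at the origin, let $\mu_c=\lim c_n^{1/n}$, and put $z_c=\mu_c^{-1}$. We write $y_i=y_i(\omega)$ for the second coordinate, or \textbf{height}, of the $i$th vertex of a walk $\omega$. An $n$-step SAW is a \textbf{half-plane walk} if $y_i>y_0$ for all $1\leq i\leq n$. It is a \textbf{bridge} if in addition $y_i\leq y_n$ for all $i$. Let $h_n$ and $b_n$ count the $n$-step half-plane walks and bridges from the origin, with $h_0=b_0=1$, and set
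\[
\chi(z)=\sum_{n\geq0}c_nz^n,\qquad H(z)=\sum_{n\geq0}h_nz^n,\qquad B(z)=\sum_{n\geq0}b_nz^n .
\]
All three series have radius of convergence $z_c$. We refer to \cite{MS} for background.

Hammersley and Welsh \cite{HW} compared these quantities in two steps. They first split a walk at an extreme point to obtain
\begin{equation}\label{eq:HW}
c_n\leq \sum_{k=0}^n h_kh_{n+1-k},
\end{equation}
and then decomposed each half-plane walk into bridges. The resulting bound $c_n\leq \exp[O(n^{1/2})]\mu_c^n$ has been improved on $\Z^2$ by Hutchcroft \cite{Hut}, by Duminil-Copin, Ganguly, Hammond and Manolescu \cite{DGHM}, by Arik\"ok, Panagiotis, Pischke and Powell \cite{APPP}, and by Lu \cite{Lu}, who obtained $\exp[o(n^{1/3})]\mu_c^n$. The inequalities between $\chi$, $H$ and $B$ used in these works are not expected to be sharp.

The conjectured behaviour is that, at $z=(1-\eps)z_c$ and as $\eps\downarrow0$,
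\begin{equation}\label{eq:exponents}
\chi(z)=\eps^{-\gamma+o(1)},\qquad H(z)=\eps^{-\gamma_1+o(1)},\qquad B(z)=\eps^{-\gamma_b+o(1)},
\end{equation}
with $\gamma=43/32$ \cite{Nien}, $\gamma_1=61/64$ \cite{Cardy} and $\gamma_b=9/16$ \cite{DG}. These three numbers are not independent. Let $\nu$ be the correlation length exponent, and let $\gamma_{11}$ be the exponent for half-plane walks that end on the boundary. Barber's scaling law \cite{Barber} states that $2\gamma_1-\gamma_{11}=\gamma+\nu$, while Duplantier and Guttmann \cite{DG} argued that $\gamma_b=\gamma_{11}+\nu$; see also \cite{CCG}. Together these predict that
\begin{equation}\label{eq:relation}
\gamma+\gamma_b=2\gamma_1 .
\end{equation}

In this note we prove \eqref{eq:relation} on the square lattice. In fact we show, at every length, that the loss in \eqref{eq:HW} is a convolution with the bridge counts, up to a polylogarithmic error. Throughout, $c$ and $C$ denote positive absolute constants that may change from line to line.

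\begin{thm}\label{thm:main}
For every $n\geq0$,
\[
\sum_{k=0}^n h_kh_{n+1-k}\;\leq\;\sum_{k=0}^n b_kc_{n-k}\;\leq\; C\log^3(n+2)\sum_{k=0}^n h_kh_{n+1-k}.
\]
Moreover, if $0<\eps\leq1/2$ and $z=(1-\eps)z_c$, then
\begin{equation}\label{eq:GF}
cH(z)^2\leq\chi(z)B(z)\leq C\log^3(1/\eps)\,H(z)^2 .
\end{equation}
In particular, if any two of the exponents in \eqref{eq:exponents} exist then so does the third, and \eqref{eq:relation} holds.
\end{thm}

The lower bounds are elementary, and their proof works in every dimension. The upper bounds come from a statement about the geometry of a typical walk. Call $t\in\{0,\ldots,n\}$ a \textbf{cut time} of an $n$-step walk if
\[
y_i\leq y_t<y_j\qquad\text{for all }i\leq t<j .
\]
Thus a horizontal line separates the walk up to time $t$ from the walk after time $t$. Let $c_n^*$ be the number of $n$-step SAWs from the origin that have at least one cut time.

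\begin{thm}\label{thm:cut}
For every $n\geq0$ we have $c_n\leq C\log^3(n+2)\,c_n^*$.
\end{thm}

Theorem \ref{thm:main} also identifies the boundary non-intersection probability. For $0<z<z_c$, sample two independent half-plane walks, starting at $(0,0)$ and at $(1,0)$, giving each walk $\omega$ probability $z^{|\omega|}/H(z)$. Let $p(z)$ be the probability that they are disjoint.

\begin{corollary}\label{cor:avoid}
If $0<\eps\leq1/2$ and $z=(1-\eps)z_c$, then
\[
\frac{c}{B(z)}\leq p(z)\leq \frac{C\log^3(1/\eps)}{B(z)}.
\]
\end{corollary}

We now describe the method and its sources. Reflecting the part of a walk that follows its highest point always produces a SAW with a cut time. This is the unfolding of \cite{HW}, which Madras \cite{Madras} also used to bound the end-to-end distance from below. The difficulty is that the unfolded walk may have many cut times at which it could be folded back, and the obvious bound on their number is a power of $n$. Our observation is that, in the plane, a walk that can be folded at each of two times in the same direction can be folded at both. The result is a new walk containing a zigzag. Zigzags were unfolded by Duminil-Copin and Hammond \cite{DCH} in their proof of sub-ballisticity, whereas we create them. The left-to-right order of the two branches at a fold is also the basis of Lu's bound \cite{Lu}, where it is used to estimate an avoidance probability. We use this order to show that two reflections commute. We then iterate, spreading the folded walks over more and more bridges.

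These results fall short of determining the asymptotics of $c_n$. They relate the three exponents without showing that any one of them exists, and they do not show that $\gamma>1$. The upper bounds use planarity, and we have nothing to add for $d\geq3$. On the honeycomb lattice, where exact methods are available, the values of $\nu$ and of the strip-crossing exponent have recently been announced \cite{OAI}.

\begin{remark}
We have not tried to optimize the power of the logarithm, and we expect that on $\Z^2$ no logarithm is needed. In high dimensions, by contrast, one expects $\chi\asymp\eps^{-1}$, $H\asymp\eps^{-1/2}$ and $B\asymp\log(1/\eps)$, so that a logarithm should be present in \eqref{eq:GF}.
\end{remark}

\section{Proof}

\subsection{Cut times and folds}

Walks start at the origin unless they are described as part of a longer walk, and we identify a walk with its sequence of steps. We write $\omega[i,j]$ for the part of $\omega$ between times $i$ and $j$. The \textbf{span} of a bridge is the height of its endpoint. For a time $t$, let $\omega^t$ be the walk obtained by exchanging north and south in all the steps after time $t$. These operations are involutions and commute with each other, but they need not preserve self-avoidance.

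Distinct cut times of a walk have distinct heights, and the part of the walk between two cut times is a bridge. Let $\mathcal A$ be the set of SAWs whose only cut time is their final time, and let $\mathcal D$ be the set of SAWs whose only cut time is $0$. Both contain the trivial walk. Write $A(z)$ and $D(z)$ for their generating functions, and put $\chi^*(z)=\sum_nc_n^*z^n$. The following is a variant of Kesten's renewal decomposition \cite{Kesten}.

\begin{lemma}\label{lem:factor}
We have $\chi^*=ABD$ and $B\chi^*=H\cdot(H-1)/z$.
\end{lemma}

\begin{proof}
Cutting a SAW at its first and last cut times writes it as a concatenation $\alpha\circ\beta\circ\delta$, where $\alpha\in\mathcal A$, $\beta$ is a bridge and $\delta\in\mathcal D$. Conversely, every such concatenation is self-avoiding, and its cut times are exactly those of its three parts. Hence $\chi^*=ABD$.

Half-plane walks correspond to trivial $\alpha$, so $H=BD$. Walks that end at their maximal height correspond to trivial $\delta$, and so have generating function $AB$. Reversing such a walk, reflecting it vertically and prepending a north step gives a bijection onto the nontrivial half-plane walks. Hence $AB=(H-1)/z$, and the second identity follows.
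\end{proof}

A \textbf{fold} is a pair $(\beta,u)$ in which $\beta$ is a bridge, $u$ is a cut time of $\beta$, and $\beta^u$ is self-avoiding. Let $k_m$ be the number of folds for which $\beta$ has length $m$. The main work is to prove the following estimate.

\begin{prop}\label{prop:folds}
For every $m\geq0$ we have $k_m\leq C\log^3(m+2)\,b_m$.
\end{prop}

We first deduce the results of the introduction from it.

\begin{proof}[Proof of Theorem \ref{thm:cut}]
Let $\omega$ be a SAW and let $t$ be the last time at which it attains its maximal height. Then $\omega^t$ is self-avoiding and has $t$ as a cut time. Write $\omega^t=\alpha\circ\beta\circ\delta$ as in Lemma \ref{lem:factor}, and put $u=t-|\alpha|$. Then $u$ is a cut time of $\beta$, and $\beta^u$ is self-avoiding because it is a part of $\omega$. So $(\beta,u)$ is a fold. The data $(\alpha,\beta,u,\delta)$ determine $\omega$, and therefore
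\begin{equation}\label{eq:unfold}
\chi(z)\leq A(z)D(z)\sum_{m\geq0}k_mz^m
\end{equation}
coefficient by coefficient. Only lengths $m\leq n$ contribute to the coefficient of $z^n$, so the claim follows from Proposition \ref{prop:folds} and the identity $\chi^*=ABD$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Comparing coefficients in Lemma \ref{lem:factor} gives
\[
\sum_{k=0}^nb_kc^*_{n-k}=\sum_{k=0}^nh_kh_{n+1-k}.
\]
The first assertion follows from this, Theorem \ref{thm:cut}, and the trivial bound $c_n^*\leq c_n$.

Now let $z=(1-\eps)z_c$. Bridges are supermultiplicative, so $b_m\leq\mu_c^m$. Splitting the sum at $m=\eps^{-2}$ and using $B(z)\geq1$, we obtain
\[
\sum_{m\geq 0}k_mz^m\leq C\log^3(1/\eps)B(z)+C\sum_{m>\eps^{-2}}\log^3(m+2)(1-\eps)^m\leq C\log^3(1/\eps)B(z).
\]
By \eqref{eq:unfold}, it follows that $\chi^*\leq\chi\leq C\log^3(1/\eps)\chi^*$. Since $z_c/2\leq z<1$ and $H\geq1+z$, we have $cH\leq(H-1)/z\leq CH$. Lemma \ref{lem:factor} now gives \eqref{eq:GF}.
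\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:avoid}]
The total weight of disjoint pairs is $pH^2$. Joining the two starting points by an edge gives a SAW in which this is the only edge in the lowest row. The SAW therefore determines the pair, and $zpH^2\leq\chi$.

Conversely, suppose that a SAW has an edge in its lowest row. Delete the first such edge, read the two remaining parts away from it, and prepend a north step to each. After translation this is a disjoint pair, and each pair arises from at most two walks. If a SAW has no edge in its lowest row, then that row contains only endpoints of the walk. In this case the walk or its reversal becomes a half-plane walk when a north step is prepended. Hence $\chi\leq 2z^{-1}pH^2+2z^{-1}H$.

Pairs in which the first walk is trivial are always disjoint, so $H\leq pH^2$. Thus $c\chi\leq pH^2\leq C\chi$, and the claim follows from \eqref{eq:GF}.
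\end{proof}

\subsection{Folding twice}

If $(\beta,u)$ is a fold of length $m$, we call $\eta=\beta^u$ a \textbf{hairpin}. Its \textbf{turning time} $u$ is the last time at which it attains its maximal height, so $\eta$ determines $(\beta,u)$. Its \textbf{rise} and \textbf{fall} are
\[
R(\eta)=y_u(\eta)\qquad\text{and}\qquad F(\eta)=y_u(\eta)-y_m(\eta).
\]
Note that $R(\eta)+F(\eta)$ is the span of $\beta$.

We say that $\eta$ is \textbf{open} if it can be extended to a doubly infinite self-avoiding path with the following properties:
\begin{itemize}
\item the part added before $\eta$ stays at heights at most $y_0(\eta)$;
\item the part added after $\eta$ stays at heights at most $y_m(\eta)$;
\item each added part eventually follows a vertical ray downwards.
\end{itemize}
An open hairpin is \textbf{clockwise} if the extension can be chosen so that the first ray lies to the left of the second. Every open hairpin is either clockwise or the left-right mirror image of a clockwise one.

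We need a standard parity fact. Let $\Gamma$ be a doubly infinite lattice path, not necessarily self-avoiding, which outside a finite set consists of one upward vertical ray and one downward vertical ray. For a vertex $v=(x,y)$ not on $\Gamma$, count the steps of $\Gamma$ that cross the level $y+1/2$ to the left of $v$. Then
\begin{equation}\label{eq:parity}
\begin{gathered}
\text{the parity of this count is unchanged if $y+1/2$ is replaced by $y-1/2$,}\\
\text{and it is constant along any path that avoids $\Gamma$.}
\end{gathered}
\end{equation}
Indeed, $\Gamma$ enters and leaves the half-row $\{(x',y):x'<x\}$ equally often, and it does so only by vertical steps. This gives the first claim. The second follows by comparing adjacent vertices. The same holds with left replaced by right.

Call $s$ a \textbf{record time} of a walk if $y_i\leq y_s$ for all $i\leq s$. Call $t$ an \textbf{escape time} if $y_j>y_t$ for all $j>t$. A cut time is a time that is both. The next lemma is the only place where we use planarity.

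\begin{lemma}\label{lem:commute}
Let $\omega$ be a SAW with a record time $s$ and an escape time $t\geq s$. If $\omega^s$ and $\omega^t$ are clockwise open hairpins, then $\omega'=(\omega^s)^t$ is self-avoiding.
\end{lemma}

\begin{proof}
Let $m$ be the length of $\omega$. In this proof $y_s$ and $y_t$ denote heights in $\omega$, and $\Delta=y_t-y_s$. The walk $\omega'[0,t]$ equals $\omega^s[0,t]$, and $\omega'[s,m]$ is the mirror image of $\omega^t[s,m]$ in the line $y=y_s$. Both are therefore self-avoiding. So if the lemma fails, there is a vertex $v$ that $\omega'$ visits once before time $s$ and once after time $t$, and $v$ does not lie on $M=\omega'[s,t]$.

The path $M$ runs from height $y_s$ to height $y_s-\Delta$. Since $s$ is a record time and $t$ is an escape time, the height of $v$ lies in $(y_s-\Delta,y_s]$. In particular $\Delta>0$. Let $\ell$ be the height of $v$ minus $1/2$, so that $y_s-\Delta<\ell<y_s$. Then $M$ crosses the level $\ell$ an odd number of times, and each crossing lies strictly to the left or strictly to the right of $v$. We show that the numbers on both sides are even, which is a contradiction.

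Take a clockwise extension of $\omega^s$. Let $\Gamma$ consist of its part from time $s$ onwards, together with the vertical ray going up from $\omega_s$. The part of the extension strictly before time $s$ stays at heights at most $y_s$, so it avoids $\Gamma$. It connects $v$ to arbitrarily low vertices that have no crossing of $\Gamma$ to their left. By \eqref{eq:parity}, $\Gamma$ crosses the level $\ell$ an even number of times to the left of $v$. From time $t$ onwards the extension stays at heights at most $y_s-\Delta$, so all of these crossings belong to $M$.

Now take a clockwise extension of $\omega^t$. Let $\Gamma'$ consist of its part up to time $t$, together with the vertical ray going up from $\omega_t$. Let $\bar v$ and $\bar\ell$ be the mirror images of $v$ and $\ell$ in the line $y=y_s$, so that $y_s<\bar\ell<y_t$. The part of the extension strictly after time $t$ stays at heights at most $y_t$, so it avoids $\Gamma'$. It connects $\bar v$ to arbitrarily low vertices that have no crossing of $\Gamma'$ to their right. Hence $\Gamma'$ crosses the level $\bar\ell$ an even number of times to the right of $\bar v$. Up to time $s$ the extension stays at heights at most $y_s$, so all of these crossings belong to $\omega[s,t]$, which is the mirror image of $M$. Thus $M$ crosses the level $\ell$ an even number of times to the right of $v$.
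\end{proof}

\subsection{Counting open hairpins}

To keep our reflections away from the two ends of the walk, we sort hairpins by their rise and fall. Suppose that $\min\{R(\eta),F(\eta)\}\geq8$. The \textbf{window} of $\eta$ is the triple $(E,Y,Z)$, where $E$ is the power of two with $8E\leq\min\{R(\eta),F(\eta)\}<16E$, and $Y$ and $Z$ are the multiples of $E$ such that
\[
Y\leq R(\eta)<Y+E\qquad\text{and}\qquad Z\leq F(\eta)<Z+E .
\]
Then $8E\leq\min\{Y,Z\}<16E$. We will use two simple counts.

First, given $E$ and an integer $L$, there are at most $16\cdot9$ windows with $|Y+Z-L|\leq4E$. Hence
\begin{equation}\label{eq:windows}
\#\bigl\{\text{windows }(E,Y,Z):E\leq m,\ |Y+Z-L|\leq4E\bigr\}\leq C\log(m+2).
\end{equation}
Second, since distinct cut times have distinct heights,
\begin{equation}\label{eq:small}
\text{each bridge gives rise to at most $16$ hairpins with $\min\{R,F\}<8$.}
\end{equation}

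Fix a length $m$, a bound $L$ and a window $(E,Y,Z)$. Let $\mathcal H$ be the set of clockwise open hairpins of length $m$ that have this window and satisfy $R+F\leq L$. Let $\mathcal S$ be the set of bridges of length $m$ whose span is at most $L$ and lies within $2E$ of $Y+Z$. Define a \textbf{square} to be a triple $(\omega,s,t)$, with $\omega$ a SAW of length $m$ and $s\leq t$, such that
\begin{enumerate}
\item[(i)] $s$ is a record time of $\omega$, with $y_s\geq Y$ and $\omega^s\in\mathcal H$;
\item[(ii)] $t$ is an escape time of $\omega$, with $y_m-y_t\geq Z$ and $\omega^t\in\mathcal H$.
\end{enumerate}

\begin{lemma}\label{lem:squares}
If $(\omega,s,t)$ is a square, then $\omega\in\mathcal S$, and $((\omega^s)^t,s,t)$ is also a square.
\end{lemma}

\begin{proof}
Write $y_i$ for heights in $\omega$, and put $\eta=\omega^s$ and $\zeta=\omega^t$.

Since $s$ is a record time of $\eta$, it is at most the turning time of $\eta$. Hence $y_i=y_i(\eta)>0$ for $0<i\leq s$. For $i>s$ we have
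\[
y_i=2y_s-y_i(\eta)\geq2Y-R(\eta)>Y-E>0 .
\]
Since $\zeta$ stays strictly below $y_t$ after time $t$, the turning time of $\zeta$ is at most $t$. Hence $y_m-y_i=y_i(\zeta)-y_m(\zeta)\geq0$ for $i\geq t$. For $i<t$ we have
\[
y_i=y_i(\zeta)\leq y_m(\zeta)+F(\zeta)=y_m-2(y_m-y_t)+F(\zeta)<y_m-Z+E<y_m .
\]
So $\omega$ is a bridge. Its span is $2y_s-R(\eta)+F(\eta)$, where $Y\leq y_s\leq R(\eta)$. This lies between $Y+Z-E$ and $R(\eta)+F(\eta)$, and therefore $\omega\in\mathcal S$.

The walk $\omega'=(\omega^s)^t$ is self-avoiding by Lemma \ref{lem:commute}. It has the same steps as $\omega$ up to time $s$ and after time $t$, and it satisfies $(\omega')^s=\zeta$ and $(\omega')^t=\eta$. So (i) and (ii) hold for $(\omega',s,t)$.
\end{proof}

We call $(\omega,s,t)\mapsto((\omega^s)^t,s,t)$ the \textbf{flip}. It is an involution on squares which exchanges the two hairpins $\omega^s$ and $\omega^t$.

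Conditions (i) and (ii) involve $s$ and $t$ separately. So if $(\omega,s_1,t_1)$ and $(\omega,s_2,t_2)$ are squares with $s_1\leq s_2$, then $(\omega,s_1,t_2)$ is a square too. A bridge that belongs to many squares therefore belongs to many more, and flipping these leads to further bridges. The next lemma makes this quantitative.

\begin{lemma}\label{lem:spread}
$|\mathcal H|\leq C\log(m+2)\,|\mathcal S|$.
\end{lemma}

\begin{proof}
Let $\pi$ be a non-negative measure on the finite set of squares, and write $\|\pi\|$ for its total mass. Say that $\pi$ is \textbf{$\theta$-spread} if
\begin{enumerate}
\item[(a)] for every $\eta\in\mathcal H$, both $\{(\omega,s,t):\omega^s=\eta\}$ and $\{(\omega,s,t):\omega^t=\eta\}$ have mass at most $1$;
\item[(b)] $\sum_t\pi(\omega,s,t)\leq\theta$ for every $\omega$ and $s$.
\end{enumerate}
Give unit mass to the square $(\beta,u,u)$ for each hairpin $\beta^u\in\mathcal H$ with turning time $u$. This defines a $1$-spread measure of total mass $|\mathcal H|$. We claim that
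\begin{equation}\label{eq:step}
\text{if $\pi$ is $\theta$-spread, then there is a $(\theta/2)$-spread $\pi'$ with $\|\pi'\|\geq\|\pi\|-4|\mathcal S|$.}
\end{equation}

Fix $\omega\in\mathcal S$, and let $x$ be the total mass of the squares $(\omega,s,t)$. Represent these squares by consecutive subintervals of $[0,x]$, with lengths equal to their masses, arranged in non-decreasing order of $s$. Let $k=\lfloor x/2\rfloor$. For $1\leq i\leq k$, let $f_i(s)$ be the length of the part of $[2i-2,2i]$ occupied by squares whose first time is $s$. Define $g_i(t)$ in the same way using the second time. Each $f_i$ and each $g_i$ has total mass $2$. Put
\[
\tilde\pi(\omega,s,t)=\frac12\sum_{i=1}^{k-1}f_i(s)\,g_{i+1}(t),
\]
where an empty sum is zero. By our choice of order, $s\leq t$ whenever $f_i(s)g_{i+1}(t)>0$. Hence $\tilde\pi$ is supported on squares. Its total mass at $\omega$ is $2\max\{k-1,0\}\geq x-4$.

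Carry out this construction for every $\omega\in\mathcal S$. By Lemma \ref{lem:squares} this accounts for all squares, so $\|\tilde\pi\|\geq\|\pi\|-4|\mathcal S|$. By construction,
\[
\sum_t\tilde\pi(\omega,s,t)\leq\sum_t\pi(\omega,s,t)\qquad\text{and}\qquad\sum_s\tilde\pi(\omega,s,t)\leq\sum_s\pi(\omega,s,t),
\]
so $\tilde\pi$ satisfies (a). Since (b) gives $f_i(s)\leq\theta$, we also have
\begin{equation}\label{eq:pointwise}
\tilde\pi(\omega,s,t)\leq\frac\theta2\sum_r\pi(\omega,r,t).
\end{equation}

Let $\pi'$ be the image of $\tilde\pi$ under the flip. The flip exchanges the two conditions in (a), so $\pi'$ satisfies (a). To check (b), fix $\omega'$ and $s$ and put $\eta=(\omega')^s$, which we may assume lies in $\mathcal H$. The flip of $(\omega',s,t)$ is $(\eta^t,s,t)$. By \eqref{eq:pointwise} and condition (a) for $\pi$,
\[
\sum_t\pi'(\omega',s,t)=\sum_t\tilde\pi(\eta^t,s,t)\leq\frac\theta2\sum_{r,t}\pi(\eta^t,r,t)=\frac\theta2\,\pi\bigl\{(\omega,r,t):\omega^t=\eta\bigr\}\leq\frac\theta2 .
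\]
This proves \eqref{eq:step}.

Applying \eqref{eq:step} $j$ times gives a $2^{-j}$-spread measure of mass at least $|\mathcal H|-4j|\mathcal S|$. The pair $(\omega,s)$ is determined by $(\omega^s,s)$, so at most $(m+1)|\mathcal H|$ such pairs occur in squares. It follows from (b) that
\[
|\mathcal H|-4j|\mathcal S|\leq2^{-j}(m+1)|\mathcal H| .
\]
Taking $j=1+\lceil\log_2(m+1)\rceil$ gives $|\mathcal H|\leq8j|\mathcal S|$.
\end{proof}

\begin{prop}\label{prop:open}
For all $m,L\geq0$, the number of open hairpins of length $m$ with $R+F\leq L$ is at most $C\log^2(m+2)$ times the number of bridges of length $m$ and span at most $L$.
\end{prop}

\begin{proof}
Hairpins with $\min\{R,F\}<8$ are accounted for by \eqref{eq:small}. For the others, left-right symmetry lets us count only the clockwise ones, at the cost of a factor $2$. Sum the bound of Lemma \ref{lem:spread} over all windows with $E\leq m$. By \eqref{eq:windows}, each bridge belongs to the set $\mathcal S$ of at most $C\log(m+2)$ of these windows.
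\end{proof}

\subsection{Counting all folds}

A hairpin can fail to be open, because its longer branch may wrap around the end of the shorter one. We deal with this by trimming both branches.

\begin{proof}[Proof of Proposition \ref{prop:folds}]
By \eqref{eq:small}, it suffices to count the folds $(\beta,u)$ of length $m$ whose hairpin has a window. Fix this window $(E,Y,Z)$, and write $y_i$ for heights in $\beta$. Let $i_1$ be the first cut time of $\beta$ with $y_{i_1}\geq Y$, and let $i_2$ be the last cut time with $y_m-y_{i_2}\geq Z$. Both conditions hold at time $u$, so $i_1\leq u\leq i_2$. Moreover,
\[
y_u-y_{i_1}<E\qquad\text{and}\qquad y_{i_2}-y_u<E .
\]
Write $\beta=\sigma\circ\beta_0\circ\tau$, where $\beta_0=\beta[i_1,i_2]$. Then $(\beta_0,u-i_1)$ is a fold, and $\beta_0$ has span less than $2E$.

We check that the hairpin $\beta^u[i_1,i_2]$ of this fold is open. All its vertices lie above height $y_u-E$. Follow $\beta^u$ backwards from time $i_1$, and forwards from time $i_2$, until it first reaches height $y_u-2E$ in each direction. This happens because the rise and fall of $\beta^u$ are at least $8E$. Then continue both ends vertically downwards. The resulting path is self-avoiding. Since $i_1$ and $i_2$ are cut times of $\beta$, neither added part rises above the end to which it is attached.

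Now fix $\sigma$ and $\tau$. By Proposition \ref{prop:open}, the number of possible folds $(\beta_0,u-i_1)$ is at most $C\log^2(m+2)$ times the number of bridges $\beta_1$ that have length $m-|\sigma|-|\tau|$ and span at most $2E$. For each such $\beta_1$, the concatenation $\sigma\circ\beta_1\circ\tau$ is a bridge of length $m$ whose span lies in $[Y+Z,Y+Z+4E]$.

Given the window, this bridge determines $(\sigma,\beta_1,\tau)$. Indeed, the cut times of a concatenation of bridges are exactly those of its parts. So $\sigma$ ends at the first cut time of height at least $Y$, and $\tau$ begins at the last cut time that lies at least $Z$ below the endpoint.

It follows that the number of folds of length $m$ with window $(E,Y,Z)$ is at most $C\log^2(m+2)$ times the number of bridges of length $m$ whose span is within $4E$ of $Y+Z$. Summing over windows and using \eqref{eq:windows} gives $k_m\leq C\log^3(m+2)\,b_m$.
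\end{proof}

\end{document}
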